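\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm,euscript,upgreek}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\bmu}{\bm{\mu}}
\newcommand{\bpsi}{\uppsi}
\newcommand{\tG}{\tilde{G}}
\newcommand{\tGf}{\tilde{G}^{\flat}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\spl}{\mathbf{s}}
\newcommand{\Trans}{\mathcal{T}}
\newcommand{\ES}{\EuScript{S}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[subsection]
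\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title{Variation of additive characters in the transfer\\ for higher coverings of $\Sp(2n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\tG$ be the $m$-fold covering of $\Sp(2n)$ over a $p$-adic field, where $m \equiv 2 \pmod 4$ and $p \nmid m/2$. We establish the endoscopic transfer of orbital integrals for $\tG$, parametrize all its genuine discrete series by enhanced L-parameters, and show that both vary with the additive character according to the formulas of W.-W.~Li and Gan--Savin for $m=2$. The main step is a Shimura correspondence for discrete series of arbitrary depth, which removes the odd part of the degree. Its proof is local and rests on an integrality property of Euler--Poincar\'e functions.
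\end{abstract}

{\scriptsize
\begin{tabular}{ll}
\textbf{MSC (2020)} & Primary 22E50; Secondary 11F70, 22E35 \\
\textbf{Keywords} & endoscopy, covering group, Shimura correspondence, local Langlands correspondence
\end{tabular}}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $F$ be a finite extension of $\mathbb{Q}_p$, let $W$ be a symplectic $F$-vector space of dimension $2n$, and put $G := \Sp(W)$. If $F$ contains $m$ distinct $m$-th roots of unity, Matsumoto's construction \cite{Ma69, BD01} gives a topological central extension
\[ 1 \to \bmu_m \to \tG \to G(F) \to 1, \qquad \bmu_m := \{z \in \CC^\times : z^m = 1\}. \]

For $m=2$ this is the metaplectic group $\Mp(W)$. Its endoscopic transfer is due to W.-W.~Li \cite{Li11}, its local Langlands correspondence (LLC) to Gan--Savin \cite{GS12}, and the character relations linking the two to C.~Luo \cite{Luo20}. All three involve an additive character $\bpsi$ of $F$. In \cite{Li24b}, Li computed the effect of $\bpsi \mapsto \bpsi_c := \bpsi(c\,\cdot)$ on the transfer, and deduced from it the corresponding theorem of Gan--Savin on the LLC. The formula extends to the Arthur packets of \cite{Li24a}, which have since been made explicit by J.~Chen \cite{Ch26}. All these works concern $m=2$.

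For every $m \equiv 2 \pmod 4$, the dual group of $\tG$ is $\Sp(2n,\CC)$ and the splitting of the L-group involves $\bpsi$; see \cite[\S 5]{Li20}. The same question thus arises, but the objects to be varied are not available when $m>2$. To our knowledge, the closest results are the following. Transfer has been established for $n=1$ in unpublished work of Hiraga--Ikeda, reported in \cite{Li20}. L-packets have been constructed for epipelagic parameters by Li \cite{Li20}, and for depth-zero supercuspidal parameters of tame coverings by Le--Zhao \cite{LZ26}. For Iwahori-spherical representations, a Shimura correspondence through Hecke algebras goes back to Savin \cite{Sa88}. For $\GL(n)$ one has the metaplectic correspondence of Flicker \cite{Fl80} and Flicker--Kazhdan \cite{FK86}, obtained from the trace formula.

In this article we construct the transfer, and the LLC for all discrete series, whenever $m \equiv 2 \pmod 4$ and $p \nmid m/2$. We then extend the variation formulas to this setting. There is no restriction on the rank or the depth, and $p=2$ is allowed. Archimedean fields offer nothing new, since they carry no non-trivial covering of $G(F)$ of degree greater than two.

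\subsection{Main results and proofs}
Throughout the article we write
\begin{equation}\label{eqn:tame}
m = er, \quad e \text{ a power of } 2, \quad r \text{ odd}, \qquad \text{and we assume } p \nmid r.
\end{equation}
The quotient $\tGf := \tG/\bmu_r$ is the $e$-fold covering of $G(F)$. Raising any preimage to the $r$-th power defines a map $\N: \tGf \to \tG$.

Suppose first that $e=2$. We use the same elliptic endoscopic data $\mathbf{G}^!$ as for $\Mp(W)$, with groups $G^! = \SO(2n'+1) \times \SO(2n''+1)$, $n'+n''=n$. Transporting Li's transfer factor by $\N$ gives a factor $\Delta^{\bpsi}_m$ for $\tG$ (Definition \ref{def:Delta}). For $c \in F^\times$, let $\zeta$ be the associated quadratic character of the Weil group. Let $\Upsilon^\zeta$ be multiplication by the character of $G^!(F)$ obtained from the spinor norm and the quadratic Hilbert symbol $(c,\cdot)_{F,2}$.

\begin{theorem}[= Theorem \ref{prop:var-transfer}]\label{prop:A}
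Assume $e=2$. Every anti-genuine $f \in C_c^\infty(\tG)$ has a transfer $\Trans^{\bpsi}_{\mathbf{G}^!, \tG}(f)$ to $G^!(F)$ relative to $\Delta^{\bpsi}_m$. For all $c \in F^\times$,
\[ \Upsilon^\zeta \circ \Trans^{\bpsi_c}_{\mathbf{G}^!, \tG} = (c,-1)_{F,2}^{n''}\, \Trans^{\bpsi}_{\mathbf{G}^!, \tG}. \]
\end{theorem}

Let $\phi$ be a bounded L-parameter valued in $\Sp(2n,\CC)$, and let $\chi$ be a character of its component group $\ES_\phi$. Transferring stable characters from the groups $G^!$ and applying Fourier inversion on $\ES_\phi$, we obtain a genuine invariant distribution $\Theta^{\bpsi}_{\phi,\chi}$ on $\tG$; see \eqref{eqn:Theta}. Let $\delta_c$ be the character \eqref{eqn:delta} of $\ES_\phi$.

\begin{theorem}[= Theorem \ref{prop:var-LLC}]\label{prop:B}
Assume $e=2$.
\begin{enumerate}
\item[(i)] For all bounded $\phi$ we have $\Theta^{\bpsi_c}_{\phi\zeta, \chi\delta_c} = \Theta^{\bpsi}_{\phi,\chi}$.
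\item[(ii)] If $\phi$ is discrete, there is a unique genuine square-integrable irreducible representation $\pi^{\bpsi}_{\phi,\chi}$ of $\tG$ whose character agrees with $\Theta^{\bpsi}_{\phi,\chi}$ on cuspidal test functions. Each genuine square-integrable irreducible representation arises from exactly one pair $(\phi,\chi)$.
\item[(iii)] For discrete $\phi$, and $g \in \GSp(W)$ with similitude factor $c$,
\[ \pi^{\bpsi_c}_{\phi\zeta, \chi\delta_c} \simeq \pi^{\bpsi}_{\phi,\chi}, \qquad \pi^{\bpsi}_{\phi,\chi} \circ \Ad(g) \simeq \pi^{\bpsi}_{\phi\zeta,\chi\delta_c}. \]
\end{enumerate}
\end{theorem}

When $m=2$, Theorems \ref{prop:A} and \ref{prop:B}(i) are the non-Archimedean cases of the two main theorems of \cite{Li24b}. We use that case as an input. What is new is the passage from degree $e$ to degree $er$, given by the next result. Here $\Pi_{2,-}$ denotes the set of classes of genuine square-integrable irreducible representations, and $\Theta_\pi$ is the character function of $\pi$.

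\begin{theorem}[= Theorems \ref{prop:geom} and \ref{prop:Shimura}]\label{prop:C}
Assume \eqref{eqn:tame}.
\begin{enumerate}
\item[(i)] If $e \leq 2$, then for every anti-genuine $f \in C_c^\infty(\tG)$ there is an anti-genuine $f^\flat \in C_c^\infty(\tGf)$ whose normalized orbital integral at $y$ equals that of $f$ at $\N(y)$, whenever $\N(y)$ is regular semisimple.
\item[(ii)] For any $e$, there is a unique bijection $\pi \mapsto \pi^\flat$ from $\Pi_{2,-}(\tG)$ onto $\Pi_{2,-}(\tGf)$ such that
\[ \Theta_\pi(\N(y)) = \Theta_{\pi^\flat}(y) \quad \text{for all elliptic regular } y \in \tGf. \]
It preserves formal degrees.
\end{enumerate}
\end{theorem}

Part (i) is proved by descent. After descent only parabolic descent and the transfer for automorphic induction remain. The link between coverings and automorphic induction is already present in \cite{FK86}.

For part (ii), we observe that $\N$ induces an isometry for the elliptic inner product. By the orthogonality relations, the problem is then to show that $\langle \Theta_\pi \circ \N, \Theta_{\pi^\flat} \rangle$ is an integer. We compute it in two ways.
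\begin{itemize}
\item The Euler--Poincar\'e function of Schneider--Stuhler \cite{SS97} expresses it through characters of finite groups, restricted to elements of order prime to $r$. This puts it in $\Z[1/r]$.
\item We redistribute the same function among the vertices of the building, with weights $\binom{-1/2}{j}\binom{-1/2}{j'}$. The resulting functions vanish on all elements of order not prime to $r$ (Proposition \ref{prop:vanishing}). This puts it in $\Z[1/2]$.
\end{itemize}
Since $r$ is odd, integrality follows.

Theorems \ref{prop:A} and \ref{prop:C} use no classification of representations. Theorem \ref{prop:B} depends on Arthur's work \cite{Ar13} through \cite{GS12, Luo20}, and inherits its hypotheses, for which see \cite[\S 1]{Li24a}. For $m>2$ we prove the character identity only on the elliptic set, and we do not classify the non-discrete tempered representations.

In \S\ref{sec:review} we recall the results to be used. Theorem \ref{prop:C}(i) is proved in \S\ref{sec:orbital}. Euler--Poincar\'e functions are studied in \S\ref{sec:EP} and applied to Theorem \ref{prop:C}(ii) in \S\ref{sec:ds}. The variation formulas are derived in \S\ref{sec:var}, which ends with some remarks.

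\subsection{Conventions}
Let $\mathfrak{o}$ be the ring of integers of $F$, $\varpi$ a uniformizer, and $\mathbb{F}_q$ the residue field. We fix an isomorphism $\mu_m(F) \simeq \bmu_m$. By \eqref{eqn:tame}, $r$ divides $q-1$.

A representation or function on $\tG$ is \emph{genuine} if $z \in \bmu_m$ acts on it by $z$. A function is \emph{anti-genuine} if $f(zx) = z^{-1}f(x)$. We fix a Haar measure on $G(F)$ and use it for all coverings. Thus $\pi(f) = \int_{G(F)} f(\tilde x)\pi(\tilde x)\,dx$ for $\pi$ genuine and $f$ anti-genuine, and formal degrees $\deg \pi$ refer to this measure.

Preimages of a subgroup $P \subset G(F)$ in $\tG$ and $\tGf$ are written $\tilde P$ and $\tilde P^\flat$. An element of a covering is called regular, elliptic, etc.\ if its image is; regular means regular semisimple. We write $G_\delta$ for the centralizer of a semisimple $\delta$, which is connected, and $D^G$ for the Weyl discriminant. On Lie algebras, $\exp$ is lifted canonically to coverings near $0$.

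\section{Review of coverings and endoscopy}\label{sec:review}
\subsection{Coverings and the power map}\label{sec:coverings}
We identify $\tGf$ with the push-out of $\tG$ along $\bmu_m \to \bmu_e$, $z \mapsto z^r$. This is the $e$-fold covering, because $(\cdot,\cdot)_{F,m}^r = (\cdot,\cdot)_{F,e}$. If $x \in \tG$ maps to $y \in \tGf$, put $\N(y) := x^r$. The map $\N$ is well defined, continuous and equivariant for conjugation. It lies over $\gamma \mapsto \gamma^r$ and satisfies
\begin{equation}\label{eqn:N}
\N(zy) = z\N(y), \qquad z \in \bmu_e .
\end{equation}
The adjoint action of $\GSp(W)$ lifts uniquely to each covering, fixing the central subgroup of roots of unity \cite[\S 4]{BD01}. It commutes with $\N$.

For commuting $g,g' \in G(F)$, let $[g,g'] \in \bmu_m$ be the commutator of their preimages in $\tG$. It is multiplicative in each variable. We need three facts.
\begin{itemize}
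\item[(C1)] If $e \leq 2$ then $[g,g']^r = 1$. Indeed, this is the commutator in $\tGf$, and commuting elements have commuting preimages in $\Mp(W)$ \cite[Chapitre 2, II.5]{MVW87}.
\item[(C2)] If $W = W_1 \oplus W_2$ orthogonally, then $[\Sp(W_1), \Sp(W_2)] = 1$, since these groups are perfect.
\item[(C3)] Let $Y \oplus Y^* \subset W$ be non-degenerate, with $Y$ and $Y^*$ totally isotropic. Suppose $Y$ is a vector space over a finite extension $K$ of $F$. Then
\[ [a,g] = (a, \det\nolimits_K g)_{K,m}^{\pm 2}, \qquad a \in K^\times, \quad g \in \GL_K(Y), \]
where the sign depends only on conventions.
\end{itemize}
For (C3), note that $[a,\cdot]$ factors through $\det_K$, so (C2) reduces us to $\dim_K Y = 1$. Then $K^\times$ is the diagonal torus of $\SL(2,K) \subset \Sp(Y \oplus Y^*)$. Over this subgroup $\tG$ restricts to Matsumoto's $m$-fold covering for $K$ \cite[\S\S 3--4]{Li20}, for which the formula is standard.

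\subsection{Harmonic analysis}
This subsection applies to coverings of any degree. For anti-genuine $f \in C_c^\infty(\tG)$ and regular $\tilde\delta$ over $\delta$, put
\[ I(\tilde\delta, f) := |D^G(\delta)|^{1/2} \int_{G_\delta(F) \backslash G(F)} f(g^{-1}\tilde\delta g)\, dg \]
if $[\delta, G_\delta(F)] = 1$, and $I(\tilde\delta,f) := 0$ otherwise. Compact tori are given volume $1$. We call $f$ \emph{cuspidal} if $I(\cdot,f)$ vanishes at all non-elliptic regular elements.

For genuine invariant functions on the elliptic regular set, put
\[ \langle \Theta, \Theta' \rangle := \sum_T |N_G(T)(F)/T(F)|^{-1} \int_{T(F)} |D^G(\delta)|\, \Theta(\tilde\delta) \overline{\Theta'(\tilde\delta)}\, d\delta, \]
where $T$ runs over the conjugacy classes of elliptic maximal tori. The following facts are available for coverings by \cite{Li12}.
\begin{itemize}
\item[(H1)] Characters of genuine representations of finite length are locally integrable functions, locally constant on the regular set. Hence, by the Weyl integration formula, a cuspidal $f$ with $I(\cdot,f) = |D^G|^{1/2}\overline{\Theta}$ on the elliptic regular set satisfies $\Tr\pi(f) = \langle \Theta_\pi, \Theta \rangle$.
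\item[(H2)] If all genuine tempered characters vanish on $f$, so do its regular orbital integrals. The same holds on Levi subgroups.
\item[(H3)] The Plancherel formula holds. Properly induced characters vanish on a cuspidal $f$, so for such $f$ it reads $f(1) = \sum_{\pi \in \Pi_{2,-}(\tG)} \deg(\pi) \Tr\pi(f)$.
\item[(H4)] The $\Theta_\pi$ with $\pi \in \Pi_{2,-}(\tG)$ are orthonormal for $\langle\cdot,\cdot\rangle$. This is the consequence of the local trace formula drawn in \cite[\S 6]{Ar93}; the formula for coverings is in \cite[\S 5.8]{Li12}.
\end{itemize}

\subsection{The twofold covering}\label{sec:twofold}
Here $e=2$, so that $\tGf = \Mp(W)$. An elliptic endoscopic datum $\mathbf{G}^!$ is a conjugacy class of $s \in \Sp(2n,\CC)$ with $s^2=1$. If $1$ and $-1$ have multiplicities $2n'$ and $2n''$, its group is the split $G^! = \SO(2n'+1) \times \SO(2n''+1)$.

Let $\gamma = (\gamma',\gamma'') \in G^!(F)$ be strongly regular, with eigenvalues $1, a_i^{\pm 1}$ and $1, b_j^{\pm 1}$ respectively. Write $\gamma \leftrightarrow \delta$ if $\delta \in G(F)$ is regular with eigenvalues $a_i^{\pm 1}, -b_j^{\pm 1}$. Such $\delta$, if any, form one stable conjugacy class, and we transport Haar measures via $G^!_\gamma \simeq G_\delta$.

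In \cite{Li11} one finds a transfer factor $\Delta^{\bpsi}(\gamma, y)$, genuine and invariant in $y \in \tGf$. It is proved there that every anti-genuine $h \in C_c^\infty(\tGf)$ has a transfer $h^! = \Trans^{\bpsi}_{\mathbf{G}^!,\tGf}(h)$, characterized modulo functions with vanishing stable orbital integrals by
\[ S(\gamma, h^!) = \sum_{\gamma \leftrightarrow \delta} \Delta^{\bpsi}(\gamma, \tilde\delta) I(\tilde\delta, h). \]
Here $S$ is the normalized stable orbital integral, and the sum is over conjugacy classes.

Put $s^!_c(\gamma) := (c, \mathrm{SN}(\gamma')\mathrm{SN}(\gamma''))_{F,2}$, where $\mathrm{SN}$ is the spinor norm, and let $\Upsilon^\zeta$ be multiplication by $s^!_c$. By \cite[Proposition 5.3.1]{Li24b},
\begin{equation}\label{eqn:Delta2}
s^!_c(\gamma)\Delta^{\bpsi_c}(\gamma,y) = (c,-1)_{F,2}^{n''}\Delta^{\bpsi}(\gamma,y).
\end{equation}

Let $\phi$ be a bounded L-parameter valued in $\Sp(2n,\CC)$. Denote its centralizer by $S_\phi$, and put $\ES_\phi := \pi_0(S_\phi)$. An element $s \in S_\phi$ with $s^2=1$ determines a datum $\mathbf{G}^!$ and a parameter $\phi^!$ of $G^!$, with stable character $S\Theta_{\phi^!}$. Let $\epsilon(\phi^{s=-1})$ be the root number of the $(-1)$-eigenspace of $s$.

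The LLC of Gan--Savin gives a bijection $(\phi,\chi) \mapsto \rho^{\bpsi}_{\phi,\chi}$ onto the genuine tempered dual of $\tGf$, where $\chi \in \ES_\phi^\vee$. Discrete parameters correspond to $\Pi_{2,-}(\tGf)$. Luo's relation, in the form of \cite[\S 3.2]{Li24b}, is
\begin{equation}\label{eqn:Luo}
\epsilon(\phi^{s=-1})\, S\Theta_{\phi^!}\bigl( \Trans^{\bpsi}_{\mathbf{G}^!,\tGf}(h) \bigr) = \sum_{\chi \in \ES_\phi^\vee} \chi(s) \Tr \rho^{\bpsi}_{\phi,\chi}(h).
\end{equation}

The group $\ES_\phi = \ES_{\phi\zeta}$ is a product of copies of $\bmu_2$, indexed by the distinct irreducible summands $\phi_i$ of symplectic type. Let $\delta_c$ be its character with components
\begin{equation}\label{eqn:delta}
\delta_{c,i} := \zeta(-1)^{\frac12\dim\phi_i}\, \epsilon(\tfrac12,\phi_i,\bpsi) \big/ \epsilon(\tfrac12,\phi_i\zeta,\bpsi).
\end{equation}
By \cite[Theorem 12.1]{GS12} and \cite[Theorem 3.3.2, Proposition 5.5.1]{Li24b}, for $g \in \GSp(W)$ with similitude factor $c$ we have
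\begin{equation}\label{eqn:GS}
\rho^{\bpsi_c}_{\phi\zeta,\chi\delta_c} \simeq \rho^{\bpsi}_{\phi,\chi}, \qquad \rho^{\bpsi}_{\phi,\chi} \circ \Ad(g) \simeq \rho^{\bpsi}_{\phi\zeta,\chi\delta_c}.
\end{equation}

\section{Orbital integrals and the power map}\label{sec:orbital}
In this section $e \leq 2$.

\subsection{Centralizers}
Fix a semisimple $\gamma_0 \in G(F)$. Put $\delta_0 := \gamma_0^r$, $H := G_{\gamma_0}$ and $M := G_{\delta_0} \supset H$. Define a character $\kappa$ of $M(F)$ by $g^{-1}\tilde\delta_0 g = \kappa(g)^{-1}\tilde\delta_0$.

\begin{lemma}\label{prop:centralizer}
The triple $(M,H,\kappa)$ is a product of triples $(M_i,H_i,\kappa_i)$, each of one of the following types.
\begin{enumerate}
\item[(a)] $H_i$ is a Levi subgroup of $M_i$, and $\kappa_i = 1$.
\item[(b)] There are a finite extension $K|F$, a cyclic extension $E|K$ of odd degree and an $E$-vector space $Y$, such that $M_i = \GL_K(Y)$ and $H_i$ is a Levi subgroup of $\GL_E(Y)$. Moreover $\kappa_i = \omega \circ \det_K$, where $\omega$ is a character of $K^\times$ with kernel $N_{E|K}(E^\times)$.
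\end{enumerate}
\end{lemma}
\begin{proof}
Decompose $W = \bigoplus W_i$ orthogonally according to the factors of the algebra with involution $F[\delta_0]$. Then $M = \prod M_i$, and we write $\gamma_0 = (\gamma_i)$ and $\delta_0 = (\delta_i)$ accordingly. The group $H$ is the product of the centralizers $H_i$ of $\gamma_i$ in $M_i$. By (C2), $\kappa_i = [\delta_i,\cdot]^{\pm 1}$.

Suppose $M_i$ is symplectic or unitary. Its center $Z$ is $\{\pm1\}$ or the norm-one group of a quadratic field extension. The group $Z$ is compact and has an open pro-$p$ subgroup. It has no non-trivial $r$-torsion, since an $r$-th root of unity lies in $F$ and is therefore fixed by the involution. As $p \nmid r$, we have $\delta_i = z^r$ for some $z \in Z$. Then $\kappa_i = 1$ by (C1).

The element $t := z^{-1}\gamma_i$ satisfies $t^r=1$, so it is diagonalizable over $F$. Choose an injection $a: \mu_r(F) \to \Z$ with $a(\lambda^{-1}) = -a(\lambda)$. The cocharacter with weight $a(\lambda)$ on the $\lambda$-eigenspace of $t$ takes values in $M_i$, and its centralizer is $H_i$. This is type (a).

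Otherwise $W_i = Y \oplus Y^*$, $M_i = \GL_K(Y)$, and $\delta_i$ is a scalar $a \in K^\times$. Put $E := K(a^{1/r})$. Since $m \in \{r,2r\}$, the character $\omega$ given by (C3) has the same kernel as $(a,\cdot)_{K,r}$, namely $N_{E|K}(E^\times)$. The algebra $K[T]/(T^r-a)$ is a product of copies of $E$ and acts on $Y$ through $\gamma_i$. Hence $Y = \bigoplus Y_j$ with each $Y_j$ an $E$-vector space, and $H_i = \prod \GL_E(Y_j)$. This is type (b).
\end{proof}

For $\varphi \in C_c^\infty(\mathfrak{m}(F))$, and $X \in \mathfrak{h}(F)$ regular in $\mathfrak{m}$, put
\[ I^{M,\kappa}(X,\varphi) := |D^M(X)|^{1/2}\int_{M_X(F)\backslash M(F)} \kappa(g)\varphi(g^{-1}Xg)\,dg. \]
This makes sense because $\kappa$ is trivial on $H(F) \supset M_X(F)$. Let $I^H$ denote the ordinary normalized orbital integral on $\mathfrak{h}(F)$.

\begin{lemma}\label{prop:Lie}
For each $\varphi$ there is $\varphi^H \in C_c^\infty(\mathfrak{h}(F))$ with $I^{M,\kappa}(X,\varphi) = I^H(X,\varphi^H)$ for all $X \in \mathfrak{h}(F)$ near $0$ that are regular in $\mathfrak{m}$.
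\end{lemma}
\begin{proof}
We may treat each factor separately. Type (a) is parabolic descent. In type (b), parabolic descent inside $\GL_E(Y)$ allows us to replace $H$ by $\GL_E(Y)$. Using $\exp$, we may work on the groups near $1$.

We now invoke the transfer for automorphic induction. Let $d := [E:K]$ and let $\tau$ generate $\mathrm{Gal}(E|K)$. For $\gamma \in \GL_E(Y)$, let $R_{ij}(\gamma)$ be the resultant of the $\tau^i$- and $\tau^j$-conjugates of its characteristic polynomial over $E$. The transfer theorem says that the normalized $\kappa$-twisted orbital integrals of a test function on $\GL_K(Y)$, multiplied by
\[ \omega\Bigl( u \prod_{0 \leq i<j<d} R_{ij}(\gamma) \Bigr)^{\pm 1}, \]
are the normalized orbital integrals of a test function on $\GL_E(Y)$. Here $u$ is a constant, which can be taken to be $1$ when $d$ is odd. The factor is that of \cite[\S 3]{HH95}, identified with the Kottwitz--Shelstad factor up to a constant in \cite{HI12}. The existence of transfer is a case of \cite{Wa08, Ng10}.

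Since $d$ is odd, each two-element subset of $\Z/d\Z$ is $\{i,i+j\}$ for a unique $i$ and a unique $1 \leq j \leq (d-1)/2$. Therefore
\[ \prod_{i<j} R_{ij}(\gamma) = \pm N_{E|K}\Bigl( \prod_{j=1}^{(d-1)/2} R_{0j}(\gamma) \Bigr). \]
Also $-1 = N_{E|K}(-1)$. So the transfer factor equals $1$.
\end{proof}

\subsection{Transfer to the covering of degree \texorpdfstring{$e$}{e}}
If $\N(y)$ is regular then so is $y$, and their images in $G(F)$ have the same centralizer. We use the same Haar measure on it for both orbital integrals.

\begin{theorem}\label{prop:geom}
For every anti-genuine $f \in C_c^\infty(\tG)$ there is an anti-genuine $f^\flat \in C_c^\infty(\tGf)$ such that
\[ I(y,f^\flat) = I(\N(y),f) \quad \text{whenever $\N(y)$ is regular.} \]
\end{theorem}
\begin{proof}
Put $\Psi(y) := I(\N(y),f)$. It is invariant, and anti-genuine by \eqref{eqn:N}.

Let $y_0 \in \tGf$ lie over a semisimple $\gamma_0$, and keep the notation of the previous subsection with $\tilde\delta_0 := \N(y_0)$. For small $X \in \mathfrak{h}(F)$, the element $\exp X = \exp(X/m)^m$ commutes with the preimages of $y_0$ in $\tG$. Hence $\N(y_0\exp X) = \tilde\delta_0\exp(rX)$.

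We apply Harish-Chandra's descent at $\tilde\delta_0$ (for coverings, see \cite[\S 4]{Li12}). For $g \in M(F)$ we have
\[ g^{-1}\tilde\delta_0\exp(rX)g = \kappa(g)^{-1}\tilde\delta_0\exp(rg^{-1}Xg). \]
Descent therefore gives $\varphi \in C_c^\infty(\mathfrak{m}(F))$ such that $\Psi(y_0\exp X) = I^{M,\kappa}(X,\varphi)$ for all small $X \in \mathfrak{h}(F)$ regular in $\mathfrak{m}$. By Lemma \ref{prop:Lie}, this equals $I^H(X,\varphi^H)$.

By (C1), $y_0$ commutes with the whole preimage of $H(F)$ in $\tGf$. Descent at $y_0$, read in the opposite direction, gives an anti-genuine $h \in C_c^\infty(\tGf)$ with $I(y_0\exp X,h) = I^H(X,\varphi^H)$ near $0$. Thus $\gamma_0$ has an open, closed and invariant neighborhood $\mathcal{V} \subset G(F)$ above which $\Psi = I(\cdot,h)$, wherever $\Psi$ is defined.

There are finitely many conjugacy classes of maximal tori $T$. On each $T(F)$ the map $\gamma \mapsto \gamma^r$ is proper, so $\Psi$ vanishes outside the preimage of a compact subset. Cover these compact sets by finitely many neighborhoods $\mathcal{V}_1,\ldots,\mathcal{V}_k$ as above, with functions $h_1, \ldots, h_k$. Then $f^\flat := \sum_i h_i \cdot \mathbf{1}_{\mathcal{V}_i \smallsetminus \bigcup_{j<i}\mathcal{V}_j}$ has the required property.
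\end{proof}

\begin{remark}
The function $f^\flat$ determines all regular orbital integrals of $f$. Indeed, for regular $\delta$, the group $G_\delta(F)$ is a product of norm-one groups, on which the $r$-th power map is bijective, and of groups $K^\times$. By (C2), (C3) and the non-degeneracy of Hilbert symbols, $[\delta,G_\delta(F)]=1$ forces $\delta$ to be an $r$-th power in $G_\delta(F)$.
\end{remark}

\section{Euler--Poincar\'e functions}\label{sec:EP}
From here until the end of \S\ref{sec:ds}, $e$ is arbitrary.

\subsection{Elements of order prime to \texorpdfstring{$r$}{r}}
Let $\Omega$ be the set of $\gamma \in G(F)$ such that $\overline{\langle\gamma\rangle}$ is compact, of pro-order prime to $r$. Since $p \nmid r$, this means that the characteristic polynomial of $\gamma$ is integral and that the roots of its reduction have order prime to $r$. So $\Omega$ is open, closed and invariant.

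If $P$ is a compact subgroup and $U$ is an open normal pro-$p$ subgroup of $P$, then $\Omega \cap P$ is the preimage of the set of elements of order prime to $r$ in $P/U$. If $\gamma \in P \smallsetminus \Omega$, then $\overline{\langle\gamma\rangle}$ contains an element of prime order $\ell \mid r$.

\begin{lemma}\label{prop:Omega}
\begin{enumerate}
\item[(i)] The map $\gamma \mapsto \gamma^r$ is a bijection of $\Omega$. For $\gamma \in \Omega$, the elements $\gamma$ and $\gamma^r$ generate the same closed subgroup. If one of them is regular, so is the other, and $|D^G(\gamma)| = |D^G(\gamma^r)|$.
\item[(ii)] If $T$ is an elliptic maximal torus, then $T(F) \subset \Omega$, and $\gamma \mapsto \gamma^r$ is an automorphism of $T(F)$.
\item[(iii)] We have $\langle \Theta \circ \N, \Theta' \circ \N \rangle = \langle \Theta,\Theta' \rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\gamma \in \Omega$, the $r$-th power map is an automorphism of $\overline{\langle\gamma\rangle}$. This gives all of (i) except the last equality. For a root $\alpha$, the number $\alpha(\gamma)$ is a unit, so $|1-\alpha(\gamma^j)| \leq |1-\alpha(\gamma)|$ for all $j \geq 1$. Since $\gamma$ is a limit of powers of $\gamma^r$, equality holds for $j=r$.

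Suppose $t \in T(F)$ has prime order $\ell \mid r$. It has an eigenvalue $\lambda \in F$ with $\lambda^2 \neq 1$. The eigenspace is totally isotropic and stable under $T$, so $T$ is not elliptic. This proves (ii). An automorphism of a compact group preserves Haar measure, so (iii) follows from (i) and (ii).
\end{proof}

\subsection{Pseudo-coefficients}\label{sec:pseudo}
For a lattice $L \subset W$, let $L^\vee$ be its dual. The vertices of the building of $G$ are the lattices with $\varpi L^\vee \subset L \subset L^\vee$, and a facet $\sigma$ is a non-empty chain of such lattices. Its stabilizer $P_\sigma$ fixes each of its vertices. The faces of a fixed chamber $C$ represent the $G(F)$-orbits of facets.

The lattices $\varpi^iL$ and $\varpi^iL^\vee$, for $L \in \sigma$ and $i \in \Z$, form a periodic chain. Let $\mathfrak{J}_\sigma$ be the set of endomorphisms of $W$ sending every member of this chain into the next smaller one. For $k \geq 1$ put
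\[ U_\sigma := G(F) \cap (1+\varpi^k\mathfrak{J}_\sigma). \]
This is the Moy--Prasad group $G(F)_{x,k+}$ for $x \in \sigma$, denoted $U_\sigma^{(k)}$ in \cite{SS97}. It is a normal pro-$p$ subgroup of $P_\sigma$, and it is the product of the $U_v$ for $v \in \sigma$. For $v \in \sigma$, the quotient $U_\sigma/U_v$ is abelian, because $\mathfrak{J}_\sigma$ lies in the order stabilizing the chain of $v$, and $\varpi$ times that order lies in $\mathfrak{J}_v$.

We always take $k$ large. For $u \in \bigcup_\sigma U_\sigma$, let $\spl(u) \in \tG$ be the $m$-th power of any preimage of $\exp(m^{-1}\log u)$. The map $\spl$ commutes with conjugation and with $\tG \to \tGf$. On $U_C$ it agrees with any splitting given over a fixed compact open subgroup, once $k$ is large. Hence $\spl$ is a homomorphism on each $U_\sigma$. We identify $U_\sigma$ with the normal subgroup $\spl(U_\sigma)$ of $\tilde P_\sigma$.

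Let $(\pi,V)$ be genuine and irreducible, and take $k$ so large that $V^{U_v} \neq 0$ for all vertices $v$. Let $\chi_\sigma$ be the character of $\tilde P_\sigma$ on $V^{U_\sigma}$, extended by zero to $\tG$. Put
\[ f_\pi := \sum_{\sigma \subset C} (-1)^{\dim\sigma}\vol(P_\sigma)^{-1}\overline{\chi_\sigma}. \]
For linear groups the next result is due to Schneider--Stuhler \cite[III.4]{SS97}. We check that it holds for coverings.

\begin{proposition}\label{prop:pseudo}
The function $f_\pi$ is cuspidal, and $I(\cdot,f_\pi) = |D^G|^{1/2}\overline{\Theta_\pi}$ on the elliptic regular set. If $\pi$ is square-integrable, then $f_\pi(1) = \deg\pi$.
\end{proposition}
\begin{proof}
We use \cite[Theorem 2.4]{MS10}. It concerns idempotent endomorphisms $E_v$ of $V$, indexed by the vertices, subject to two conditions:
\begin{itemize}
\item $E_v$ and $E_{v'}$ commute when $v$ and $v'$ are adjacent;
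\item $E_vE_{v''}E_{v'} = E_vE_{v'}$ when $v''$ is adjacent to $v$ and lies in the hull of $v$ and $v'$.
\end{itemize}
It asserts that for every convex subcomplex $\Sigma$, the chain complex of $\Sigma$ with coefficients $(\prod_{v \in \sigma}E_v)V$ resolves $V_\Sigma := \sum_{v \in \Sigma}E_vV$.

Let $E_v$ be the projector onto $V^{U_v}$. The first condition holds because $\spl$ is a homomorphism on each $U_\sigma$. For the second, $U_{v''} \subset U_vU_{v'}$ in $G(F)$, as in \textit{loc.\ cit.} Write $u \in U_{v''}$ as $u_1u_2$ accordingly. Then $u$ and $u_1$, hence also $u_2$, lie in $U_{\{v,v''\}}$. So $\spl(u) = \spl(u_1)\spl(u_2)$, and the second condition follows.

For the whole building we obtain a projective resolution of $V$, by sums of the representations compactly induced from the $V^{U_\sigma}$. Thus $\Tr\rho(f_\pi) = \sum_i(-1)^i\dim\operatorname{Ext}^i(\pi,\rho)$ for genuine $\rho$ of finite length. Let $\rho$ be induced from an irreducible representation of a proper Levi subgroup, twisted by an unramified character $\eta$. The left side is independent of $\eta$, since $f_\pi$ is supported on compact subgroups. The right side vanishes for generic $\eta$, by Frobenius reciprocity and a comparison of central characters. By (H2) and parabolic descent, $f_\pi$ is cuspidal.

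Let $\tilde\delta$ be elliptic regular. It fixes finitely many facets, and
\[ |D^G(\delta)|^{-1/2}\,\overline{I(\tilde\delta,f_\pi)} = \sum_{\delta\sigma=\sigma}(-1)^{\dim\sigma}\Tr(\tilde\delta \mid V^{U_\sigma}) = \Tr(\tilde\delta \mid V_\Sigma). \]
The second equality is the Hopf trace formula, for any finite, convex, $\delta$-stable $\Sigma$ containing these facets.

Choose a vertex $v$ fixed by $\delta$ and a small compact open subgroup $J \subset \tilde P_v$. We may assume that the left side and $\Theta_\pi$ are constant on $\tilde\delta J$, and that the fixed points of all elements of $\tilde\delta J$ lie in one bounded set. Take $\Sigma$ stable under $P_v$ and so large that it contains this set and $V^J \subset V_\Sigma$. Averaging over $\tilde\delta J$ shows that the displayed quantity is $\Theta_\pi(\tilde\delta)$.

The last assertion now follows from (H1), (H3) and (H4).
\end{proof}

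\subsection{Redistribution among the vertices}
Let $X$ be a symplectic $\mathbb{F}_q$-vector space. An \emph{isotropic flag of length $j \geq 0$} is a chain $0 \neq Y_1 \subsetneq \cdots \subsetneq Y_j$ of totally isotropic subspaces.

Let $t \in \Sp(X)$ satisfy $t^\ell = 1$ for a prime $\ell \mid r$. Since $\ell \mid q-1$, the space $X$ is the sum of the eigenspaces $X(\lambda)$ of $t$. The \emph{shadow} of a $t$-stable isotropic flag is the family, indexed by $\lambda$, of the sets
\[ \bigl\{ Y \cap X(\lambda) : Y \in \{0, X, Y_1, \ldots, Y_j, Y_1^\perp, \ldots, Y_j^\perp\} \bigr\}. \]

\begin{lemma}\label{prop:shadow}
Suppose $t \neq 1$. Fix a shadow, and let $a_j$ be the number of $t$-stable isotropic flags of length $j$ with this shadow. Then $\sum_j a_j\binom{-1/2}{j} = 0$.
\end{lemma}
\begin{proof}
For an integer $d \geq 0$, consider the $t$-stable filtrations
\[ 0 = Z_{-d-1} \subset Z_{-d} \subset \cdots \subset Z_d = X, \qquad Z_i^\perp = Z_{-i-1}, \]
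with repetitions allowed. The non-zero terms among $Z_{-d},\ldots,Z_{-1}$ form an isotropic flag. A flag of length $j$ arises from $\binom dj$ filtrations, by choosing the positions of the jumps. So $\sum_j a_j\binom dj$ counts the filtrations with the given shadow.

We count them again, one eigenspace at a time. Let $\Lambda$ contain one element of each pair $\{\lambda,\lambda^{-1}\}$ of eigenvalues different from $1$; note that $\lambda \neq \lambda^{-1}$, as $\ell$ is odd. A filtration as above amounts to a self-dual filtration of $X(1)$, together with an arbitrary filtration of $X(\lambda)$ in $2d+1$ steps for each $\lambda \in \Lambda$. The shadow prescribes an isotropic flag of some length $j_1$ in $X(1)$, and a flag with $j_\lambda \geq 1$ graded pieces in each $X(\lambda)$. Hence
\[ \sum_j a_j\binom dj = \binom{d}{j_1}\prod_{\lambda\in\Lambda}\binom{2d+1}{j_\lambda}. \]
This is an identity of polynomials in $d$. Since $\Lambda \neq \varnothing$, the right side vanishes at $d=-1/2$.
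\end{proof}

Let $v = L$ be a vertex. The spaces $X^+ := L^\vee/L$ and $X^- := L/\varpi L^\vee$ are symplectic over $\mathbb{F}_q$. Vertices $L' \supsetneq L$ correspond to the non-zero totally isotropic subspaces $L'/L$ of $X^+$. Vertices $L' \subsetneq L$ correspond to the non-zero totally isotropic subspaces $\varpi (L')^\vee/\varpi L^\vee$ of $X^-$. So a facet $\sigma \ni v$ is the same as a pair of isotropic flags in $X^+$ and $X^-$. If their lengths are $j^+$ and $j^-$, put
\[ w(v,\sigma) := \binom{-1/2}{j^+}\binom{-1/2}{j^-}. \]
This lies in $\Z[1/2]$, because $\binom{-1/2}{j} = (-1/4)^j\binom{2j}{j}$. As $v$ runs through $\sigma$, the pair $(j^+,j^-)$ runs through all pairs with sum $\dim\sigma$. Vandermonde's identity gives
\begin{equation}\label{eqn:weights}
\sum_{v\in\sigma} w(v,\sigma) = \binom{-1}{\dim\sigma} = (-1)^{\dim\sigma}.
\end{equation}

Keep $(\pi,V)$ as in \S\ref{sec:pseudo}. For $v \in C$, define a class function on $\tilde P_v/U_v$ by
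\[ \Phi_v := \sum_{v\in\sigma\subset C} w(v,\sigma)\Ind_{\tilde P_\sigma}^{\tilde P_v}(\chi_\sigma), \]
and extend it by zero to $\tG$. It is a $\Z[1/2]$-linear combination of characters. The function $\vol(P_v)^{-1}\Ind(\chi_\sigma)$ is an average of conjugates of $\vol(P_\sigma)^{-1}\chi_\sigma$. So \eqref{eqn:weights} implies that every invariant distribution takes the same value on $f_\pi$ and on
\begin{equation}\label{eqn:fprime}
f'_\pi := \sum_{v\in C}\vol(P_v)^{-1}\overline{\Phi_v}.
\end{equation}

\begin{proposition}\label{prop:vanishing}
The function $\Phi_v$ vanishes outside the preimage of $\Omega$.
\end{proposition}
\begin{proof}
Let $\tilde\gamma \in \tilde P_v$ lie over $\gamma \notin \Omega$. Choose $t \in \overline{\langle\gamma\rangle}$ of prime order $\ell \mid r$. The formula for induced characters gives
\begin{equation}\label{eqn:Phi}
\Phi_v(\tilde\gamma) = \sum_{\sigma\ni v,\ \gamma\sigma=\sigma} w(v,\sigma)\Tr(\tilde\gamma \mid V^{U_\sigma}),
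\end{equation}
where $\sigma$ now runs over facets of the whole building. A facet fixed by $\gamma$ is fixed by $t$. Define the shadow of a $t$-fixed facet $\sigma \ni v$ to be the pair of shadows of its flags in $X^+$ and $X^-$.

As $\ell \mid q-1$, we have $W = \bigoplus_\lambda W(\lambda)$, and every $t$-stable lattice is the sum of its intersections with the $W(\lambda)$. In particular, $t$ acts non-trivially on $X^+$ or on $X^-$. By Lemma \ref{prop:shadow}, the sum of $w(v,\sigma)$ over the $t$-fixed facets with a given shadow is zero, since it factors into a sum for $X^+$ times a sum for $X^-$.

Whether $\gamma$ fixes a $t$-fixed $\sigma$ depends only on the shadow, because $\gamma$ preserves each $X^\pm(\lambda)$. It remains to show that the trace in \eqref{eqn:Phi} also depends only on the shadow.

Put $A := U_\sigma/U_v$, an abelian $p$-group, viewed inside $\tilde P_v/U_v$. Then
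\[ \Tr(\tilde\gamma \mid V^{U_\sigma}) = |A|^{-1}\sum_{a\in A}\chi_v(\tilde\gamma a). \]
Since $\ell \neq p$, we have $A = A^t \times B$, where $A^t$ is the group of fixed points of $t$ and $B = [A,t]$. Both factors are normalized by $\gamma$. An element of $B$ fixed by $\gamma$ is fixed by $t$, hence trivial. So $b \mapsto \gamma^{-1}b\gamma b^{-1}$ is a bijection of $B$. For $a \in A^t$ and $b \in B$,
\[ b(\tilde\gamma a)b^{-1} = \tilde\gamma a \cdot (\gamma^{-1}b\gamma b^{-1}). \]
Thus all elements of $\tilde\gamma aB$ are conjugate to $\tilde\gamma a$, and
\[ \Tr(\tilde\gamma \mid V^{U_\sigma}) = |A^t|^{-1}\sum_{a\in A^t}\chi_v(\tilde\gamma a). \]

Again since $\ell \neq p$, the group $A^t$ is the image of the centralizer of $t$ in $U_\sigma$. This centralizer is $G(F) \cap (1+\varpi^k\mathfrak{J}_\sigma^t)$, where $\mathfrak{J}_\sigma^t$ is the centralizer of $t$ in $\mathfrak{J}_\sigma$. Intersecting the periodic chain of $\sigma$ with $W(\lambda)$ and deleting repetitions gives a chain in $W(\lambda)$, which is determined by the shadow. An endomorphism commuting with $t$ lies in $\mathfrak{J}_\sigma$ if and only if, for each $\lambda$, it sends every member of this chain into the next smaller one. Hence $A^t$, as a subgroup of $\tilde P_v/U_v$, depends only on the shadow.
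\end{proof}

The degree of the covering played no role in Propositions \ref{prop:pseudo} and \ref{prop:vanishing}. They hold for $\tGf$ as well, with the same $r$ and $\Omega$.

\section{Correspondence of discrete series}\label{sec:ds}
\subsection{Integrality}
By Lemma \ref{prop:Omega}(i) and \eqref{eqn:N}, each element of $\tG$ above $\Omega$ is uniquely of the form $z\N(y)$, with $z \in \bmu_r$ and $y \in \tGf$ above $\Omega$. For anti-genuine $h \in C_c^\infty(\tGf)$, define
\[ h^\sharp(z\N(y)) := z^{-1}h(y) \]
for such $z$ and $y$, and put $h^\sharp := 0$ elsewhere. The $r$-th power map is a homeomorphism of $\Omega \cap P_v$ for each vertex $v$, so $h^\sharp$ is an anti-genuine element of $C_c^\infty(\tG)$. The map $h \mapsto h^\sharp$ commutes with conjugation. By Lemma \ref{prop:Omega}(i),
\begin{equation}\label{eqn:sharp}
h^\sharp(1) = h(1), \qquad I(\N(y),h^\sharp) = I(y,h) \quad \text{for regular $y$ above $\Omega$.}
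\end{equation}

Let $\pi$ and $\rho$ be genuine irreducible representations of $\tG$ and $\tGf$ respectively. Put
\[ a(\pi,\rho) := \langle \Theta_\pi\circ\N, \Theta_\rho \rangle. \]
By \eqref{eqn:sharp}, Proposition \ref{prop:pseudo}, Lemma \ref{prop:Omega} and (H1), the function $f_\rho^\sharp$ is cuspidal and
\begin{equation}\label{eqn:a}
\Tr\pi(f_\rho^\sharp) = a(\pi,\rho).
\end{equation}

\begin{proposition}\label{prop:integrality}
We have $a(\pi,\rho) \in \Z$.
\end{proposition}
\begin{proof}
For $\sigma \subset C$, consider the finite groups $\Gamma_\sigma := \tilde P_\sigma/U_\sigma$ and $\Gamma_\sigma^\flat := \tilde P_\sigma^\flat/U_\sigma = \Gamma_\sigma/\bmu_r$. The map $\N$ descends to $\Gamma_\sigma^\flat \to \Gamma_\sigma$.

Let $\eta_\sigma$ be the character of $\Gamma_\sigma$ on the $U_\sigma$-invariants of $\pi$. The Adams operation $x \mapsto \eta_\sigma(x^r)$ is a virtual character of $\Gamma_\sigma$, constant on cosets of $\bmu_r$. Hence $\eta_\sigma\circ\N$ is a virtual character of $\Gamma_\sigma^\flat$.

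Let $\xi$ be a genuine class function on $\Gamma^\flat_\sigma$, and put $h := \vol(P_\sigma)^{-1}\overline{\xi}$. The $r$-th power map permutes the elements of order prime to $r$ in $P_\sigma/U_\sigma$. It follows that $h^\sharp$ is supported on $\tilde P_\sigma$ and factors through $\Gamma_\sigma$, and that
\begin{equation}\label{eqn:finite}
\Tr\pi(h^\sharp) = \bigl( \mathbf{1}_\Omega \cdot (\eta_\sigma\circ\N),\ \xi \bigr)_{\Gamma_\sigma^\flat}.
\end{equation}
Here $(\cdot,\cdot)$ is the usual inner product of class functions, and $\mathbf{1}_\Omega$ is the characteristic function of the elements of order prime to $r$.

Let $b$ be the largest divisor of $|\Gamma^\flat_\sigma|$ whose prime factors divide $r$. A nilpotent subgroup of $\Gamma^\flat_\sigma$ is a product $N_1 \times N_2$, with $|N_1|$ dividing $b$ and $|N_2|$ prime to $r$. On it, $b\mathbf{1}_\Omega$ is an integral multiple of $\Ind_{N_2}^{N_1 \times N_2}(1)$. By Brauer's characterization of characters, $b\mathbf{1}_\Omega$ is a virtual character. Now apply \eqref{eqn:finite} to the characters $\xi = \chi_\sigma$ attached to $\rho$. Together with \eqref{eqn:a}, this gives $a(\pi,\rho) \in \Z[1/r]$.

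The distribution $h \mapsto \Tr\pi(h^\sharp)$ is invariant, so in \eqref{eqn:a} we may replace $f_\rho$ by the function $f'_\rho$ of \eqref{eqn:fprime}. Apply \eqref{eqn:finite} to the functions $\xi = \Phi_v$ attached to $\rho$. By Proposition \ref{prop:vanishing}, the factor $\mathbf{1}_\Omega$ can be dropped. Therefore
\[ a(\pi,\rho) = \sum_{v\in C}(\eta_v\circ\N, \Phi_v)_{\Gamma_v^\flat} \in \Z[1/2]. \]
Finally, $\Z[1/r]\cap\Z[1/2] = \Z$.
\end{proof}

\subsection{The correspondence}
\begin{theorem}\label{prop:Shimura}
There is a unique bijection $\pi \mapsto \pi^\flat$ from $\Pi_{2,-}(\tG)$ onto $\Pi_{2,-}(\tGf)$ such that $\Theta_\pi\circ\N = \Theta_{\pi^\flat}$ on the elliptic regular set. It satisfies $\deg\pi = \deg\pi^\flat$, and it commutes with the action of $\GSp(W)$.
\end{theorem}
\begin{proof}
Let $\rho \in \Pi_{2,-}(\tGf)$. Apply (H3) on $\tG$ to $f_\rho^\sharp$. By Proposition \ref{prop:pseudo}, \eqref{eqn:sharp} and \eqref{eqn:a},
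\begin{equation}\label{eqn:deg}
0 < \deg\rho = f_\rho^\sharp(1) = \sum_{\pi\in\Pi_{2,-}(\tG)} a(\pi,\rho)\deg\pi.
\end{equation}
By (H4) and Lemma \ref{prop:Omega}(iii), the functions $\Theta_\pi\circ\N$ are orthonormal, and $\Theta_\rho$ has norm $1$. Bessel's inequality gives $\sum_\pi |a(\pi,\rho)|^2 \leq 1$. The $a(\pi,\rho)$ are integers, so \eqref{eqn:deg} shows that exactly one of them is non-zero, that it equals $1$, and that $\deg\pi = \deg\rho$ for this $\pi$. Then $\Theta_\pi\circ\N - \Theta_\rho$ has norm zero. Being locally constant, it vanishes on the elliptic regular set.

We have defined a map $\rho \mapsto \pi$, which is injective by (H4). To prove surjectivity, let $\pi \in \Pi_{2,-}(\tG)$ and put $h := \mathbf{1}_\Omega\cdot(f_\pi\circ\N)$. This is an anti-genuine test function on $\tGf$, with $h^\sharp = \mathbf{1}_\Omega f_\pi$. By \eqref{eqn:sharp} and Proposition \ref{prop:pseudo}, it is cuspidal, $h(1) = \deg\pi$, and $\Tr\rho(h) = \overline{a(\pi,\rho)}$ for all $\rho$. By (H3) on $\tGf$, some $\rho \in \Pi_{2,-}(\tGf)$ has $a(\pi,\rho) \neq 0$. By the first paragraph, $\pi$ is the image of $\rho$.

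Uniqueness follows from (H4). Equivariance follows from uniqueness, since $\Ad(g)$ commutes with $\N$.
\end{proof}

\section{Variation of additive characters}\label{sec:var}
In the first two subsections $e=2$, that is, $m = 2r$.

\subsection{Effect on transfer}
Fix $\mathbf{G}^!$. For strongly regular $\gamma \in G^!(F)$ and regular $\delta \in G(F)$, write $\gamma \leftrightarrow_m \delta$ if $\delta = \delta_1^r$ for some $\delta_1$ with $\gamma \leftrightarrow \delta_1$. In the notation of \S\ref{sec:twofold}, such a $\delta$ has eigenvalues $a_i^{\pm r}, -b_j^{\pm r}$. The $\gamma$ for which these are distinct form a dense open set.

The element $\delta_1$ is determined by $\gamma$ and $\delta$. Indeed, two choices are conjugate under some $g \in G(\overline F)$. This $g$ centralizes $\delta$, so it lies in the torus $G_\delta$, which contains $\delta_1$. Moreover $G_{\delta_1} = G_\delta$, so $\delta_1 \mapsto \delta_1^r$ induces a bijection between the conjugacy classes with $\gamma \leftrightarrow \delta_1$ and those with $\gamma \leftrightarrow_m \delta$.

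\begin{definition}\label{def:Delta}
Let $\gamma \leftrightarrow_m \delta = \delta_1^r$, and let $y \in \tGf$ lie over $\delta_1$. Put
\[ \Delta^{\bpsi}_m(\gamma, z\N(y)) := z\Delta^{\bpsi}(\gamma,y), \qquad z \in \bmu_m. \]
On non-corresponding pairs, put $\Delta^{\bpsi}_m := 0$.
\end{definition}

By \eqref{eqn:N} and the uniqueness of $\delta_1$, this is well defined. It is genuine and invariant in the second variable.

\begin{theorem}\label{prop:var-transfer}
For every anti-genuine $f \in C_c^\infty(\tG)$ there is $f^! \in C_c^\infty(G^!(F))$ such that
\[ S(\gamma,f^!) = \sum_{\gamma\leftrightarrow_m\delta}\Delta^{\bpsi}_m(\gamma,\tilde\delta)I(\tilde\delta,f) \]
for all $\gamma$ in the dense open set above. Its class $\Trans^{\bpsi}_{\mathbf{G}^!,\tG}(f)$ modulo functions with vanishing stable orbital integrals is unique. For all $c \in F^\times$,
\[ \Upsilon^\zeta\circ\Trans^{\bpsi_c}_{\mathbf{G}^!,\tG} = (c,-1)_{F,2}^{n''}\,\Trans^{\bpsi}_{\mathbf{G}^!,\tG}. \]
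\end{theorem}
\begin{proof}
Take $f^\flat$ as in Theorem \ref{prop:geom}. Choosing $\tilde\delta = \N(y)$ in each term, the sum becomes $\sum_{\gamma\leftrightarrow\delta_1}\Delta^{\bpsi}(\gamma,y)I(y,f^\flat)$. So we may take
\begin{equation}\label{eqn:factor}
\Trans^{\bpsi}_{\mathbf{G}^!,\tG}(f) = \Trans^{\bpsi}_{\mathbf{G}^!,\tGf}(f^\flat).
\end{equation}
Uniqueness holds because stable orbital integrals are locally constant on the strongly regular set.

By Definition \ref{def:Delta}, the identity \eqref{eqn:Delta2} holds for the factors $\Delta_m$. The character $s^!_c$ is stably invariant \cite[\S 4.1]{Li24b}, so $\Upsilon^\zeta$ multiplies $S(\gamma,\cdot)$ by $s^!_c(\gamma)$. The last formula follows.
\end{proof}

\subsection{Effect on the local Langlands correspondence}
Let $\phi$ be bounded, and let $s \in S_\phi$ satisfy $s^2=1$. Put
\[ T^{\bpsi}_{\phi,s}(f) := \epsilon(\phi^{s=-1})\,S\Theta_{\phi^!}\bigl(\Trans^{\bpsi}_{\mathbf{G}^!,\tG}(f)\bigr). \]
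By \eqref{eqn:factor} and \eqref{eqn:Luo}, this depends only on the image $x$ of $s$ in $\ES_\phi$. Every $x$ arises in this way. Define
\begin{equation}\label{eqn:Theta}
\Theta^{\bpsi}_{\phi,\chi} := |\ES_\phi|^{-1}\sum_{x\in\ES_\phi}\chi(x)T^{\bpsi}_{\phi,x}.
\end{equation}

\begin{theorem}\label{prop:var-LLC}
Let $c \in F^\times$, and let $g \in \GSp(W)$ have similitude factor $c$.
\begin{enumerate}
\item[(i)] For all bounded $\phi$ and all $\chi \in \ES_\phi^\vee$, we have $\Theta^{\bpsi_c}_{\phi\zeta,\chi\delta_c} = \Theta^{\bpsi}_{\phi,\chi}$.
\item[(ii)] For discrete $\phi$, there is a unique $\pi^{\bpsi}_{\phi,\chi} \in \Pi_{2,-}(\tG)$ such that $\Tr\pi^{\bpsi}_{\phi,\chi}(f) = \Theta^{\bpsi}_{\phi,\chi}(f)$ for all cuspidal $f$. The map $(\phi,\chi) \mapsto \pi^{\bpsi}_{\phi,\chi}$ is a bijection onto $\Pi_{2,-}(\tG)$.
\item[(iii)] For discrete $\phi$, we have $\pi^{\bpsi_c}_{\phi\zeta,\chi\delta_c} \simeq \pi^{\bpsi}_{\phi,\chi}$ and $\pi^{\bpsi}_{\phi,\chi}\circ\Ad(g) \simeq \pi^{\bpsi}_{\phi\zeta,\chi\delta_c}$.
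\end{enumerate}
\end{theorem}
\begin{proof}
By \eqref{eqn:factor}, \eqref{eqn:Luo} and Fourier inversion,
\begin{equation}\label{eqn:pullback}
\Theta^{\bpsi}_{\phi,\chi}(f) = \Tr\rho^{\bpsi}_{\phi,\chi}(f^\flat).
\end{equation}
The function $f^\flat$ does not involve $\bpsi$, so (i) follows from \eqref{eqn:GS}.

For discrete $\phi$, define $\pi = \pi^{\bpsi}_{\phi,\chi}$ by $\pi^\flat = \rho^{\bpsi}_{\phi,\chi}$, using Theorem \ref{prop:Shimura}. This gives a bijection onto $\Pi_{2,-}(\tG)$. Let $f$ be cuspidal. Then $I(\cdot,f^\flat)$ vanishes on a dense subset of the non-elliptic regular elements, so $f^\flat$ is cuspidal. In the Weyl integration formula for $\Tr\pi(f)$, substitute $\delta = \gamma^r$ on each elliptic torus. Lemma \ref{prop:Omega} and Theorems \ref{prop:geom} and \ref{prop:Shimura} give $\Tr\pi(f) = \Tr\pi^\flat(f^\flat)$. By \eqref{eqn:pullback}, this is the required identity. Taking $f = f_\pi$ and using (H4) proves uniqueness.

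Finally, (iii) follows from \eqref{eqn:GS}, because $\pi \mapsto \pi^\flat$ is independent of $\bpsi$ and commutes with $\Ad(g)$.
\end{proof}

\subsection{Remarks on other degrees and open points}
When $m$ is odd and prime to $p$, we have $\tGf = G(F)$. Theorem \ref{prop:geom} then transfers test functions from $\tG$ to $\Sp(2n,F)$. Theorem \ref{prop:Shimura} and \cite{Ar13} parametrize $\Pi_{2,-}(\tG)$ by enhanced discrete parameters valued in $\SO(2n+1,\CC)$, which is the dual group in this case. When $4 \mid m$, Theorem \ref{prop:Shimura} reduces the classification of discrete series, with their formal degrees and the action of $\GSp(W)$, to coverings whose degree is a power of $2$.

Three points are left open for $m>2$. First, we expect that $\Tr\pi(f) = \Tr\pi^\flat(f^\flat)$ for all $f$ when $e \leq 2$, and that this extends to tempered representations; we have proved it only for square-integrable $\pi$ and cuspidal $f$. Secondly, the hypothesis $p \nmid r$ is essential to our method, since without it the $r$-th power map is not surjective on elliptic tori. Thirdly, we have not compared our normalizations with those of Hiraga--Ikeda, or with the explicit packets of \cite{Li20, LZ26}.

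\end{document}
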